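\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cI}{\mathcal I}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}

\title[Curves with Missing Degrees]{Sharp $\ell^p$-Improving for Discrete Fractional Integrals and Averages on Curves with Missing Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all $\ell^p\to\ell^q$ bounds, endpoints included, for discrete fractional integrals and averages along three families of polynomial curves. In each dimension $d\ge3$, these contain the moment curve, every curve obtained by dropping one degree, and the odd and even moment curves, from which about half of the degrees are absent. The proof rests on an incidence theorem and needs no mean value estimate of Vinogradov type.
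\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma(n)=(P_1(n),\dots,P_d(n))$, where the $P_i\in\Z[X]$ have degrees $1\le k_1<\dots<k_d=k$. Put
$$D=k_1+\dots+k_d,\qquad \Delta_k=\frac{k(k+1)}2,$$
so that $\Delta_k-D$ is the sum of the degrees missing from $\gamma$. For $f:\Z^d\to\mathbb C$ and $0<\lambda<1$, set
$$A_Nf(x)=\frac1N\sum_{n=1}^Nf(x-\gamma(n)),\qquad I_\lambda f(x)=\sum_{n=1}^\infty\frac{f(x-\gamma(n))}{n^\lambda}.$$
We call $\gamma$ \emph{admissible} if it is of one of the following types.
\begin{itemize}
\item[(i)] $k\ge3$ and $\Delta_k-D\le k-2$.
\item[(ii)] For some $2\le j<d$, the degrees are $1,2,\dots,j,\ j+2,j+4,\dots,k$.
\item[(iii)] $d\ge3$, and the $P_i$ are either odd polynomials of degrees $1,3,\dots,2d-1$ or even polynomials of degrees $2,4,\dots,2d$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\gamma$ be admissible, $0<\lambda<1$ and $p,q\in[1,\infty]$. Then $I_\lambda$ is bounded from $\ell^p(\Z^d)$ to $\ell^q(\Z^d)$ if and only if
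$$\frac1q\le\frac1p-\frac{1-\lambda}{D},\qquad \frac1p>1-\lambda,\qquad\frac1q<\lambda.$$
\end{theorem}

The same argument gives the norm of the averages with no loss, even at the critical exponent $p=q'=2-1/D$.

\begin{corollary}\label{cor:avg}
If $\gamma$ is admissible and $1\le p\le q\le\infty$, then
$$\|A_N\|_{\ell^p\to\ell^q}\sim N^{-D(\frac1p-\frac1q)}+N^{-\frac1p}+N^{\frac1q-1}.$$
\end{corollary}

For the moment curve $(n,\dots,n^d)$, Glidewell \cite{Gl} proved Theorem \ref{thm:main} off the line of equality and Corollary \ref{cor:avg} with a loss of $N^\epsilon$. For $d\ge3$ that curve is of type (i); the endpoint of Theorem \ref{thm:main} for $d=2$ is already known (see \cite{Pi}). Our main point is that degrees may be missing. For $d\ge3$, every curve with $k=d+1$ is of type (i) or (ii), and type (iii) contains
$$(n,n^3,\dots,n^{2d-1})\qquad\text{and}\qquad(n^2,n^4,\dots,n^{2d}).$$
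For all admissible curves we obtain \cite[Conjecture 1]{DHV} without its $N^\epsilon$, and for the admissible monomial curves we obtain \cite[Conjecture 1]{Kim}. We do not prove these conjectures for every curve: for instance, $(n,n^k)$ with $k$ large is beyond our method.

Both results come from a counting estimate. For finite nonempty $E,F\subset\Z^d$, write
$$\cI_N=\#\{(x,n)\in E\times[N,2N):x+\gamma(n)\in F\},\qquad M=(|E||F|)^{1/2},\qquad\rho=\frac{\cI_N}M.$$
We regard the counted pairs as edges of a bipartite graph, with \emph{label} $n$. Then $\rho\le N$ is the geometric mean of the two average degrees.

\begin{theorem}\label{thm:count}
If $\gamma$ is admissible, there is $0<\delta<1$ such that
$$M\gtrsim N^D(\rho/N)^{2D-1-\delta}\qquad\text{whenever }\rho\ge\sqrt{2N}.$$
\end{theorem}

The exponent $2D-1$ corresponds to the critical estimate for $A_N$, and the gain $\delta$ yields the endpoints. Theorem \ref{thm:count} depends in turn on an incidence theorem. Call a curve with integer polynomial components \emph{complete of degree $k$} if its components and the constants span exactly the polynomials of degree at most $k$.

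\begin{theorem}\label{thm:inc}
Let $\widetilde\gamma:\Z\to\Z^m$ be complete of degree $k\ge2$, let $E,F\subset\Z^m$ be finite and nonempty, and let $G$ be a set of pairs $(x,n)\in E\times[1,2N]$ with $x+\widetilde\gamma(n)\in F$. If $\alpha=|G|/|E|$ and $\beta=|G|/|F|$ are both at least $N^\epsilon$, then
$$|G|\ge c_{k,\epsilon}N^{-\epsilon}\max(\alpha,\beta)^k\min(\alpha,\beta)^{\Delta_k+1-k}.$$
\end{theorem}

Theorem \ref{thm:inc} is strongest when $\alpha=\beta$. For types (ii) and (iii) we create this balance by pairing each edge with a reversed edge, the two labels adding up to a fixed $\xi$. The pairing also restores the missing degrees, because $P_i(n)$ and $P_i(\xi-n)$ together produce a polynomial of degree $k_i-1$.

Section \ref{sec:op} deduces Theorem \ref{thm:main} from Theorem \ref{thm:count}. Sections \ref{sec:inc} and \ref{sec:count} prove Theorems \ref{thm:inc} and \ref{thm:count}, and Section \ref{sec:cor} proves the corollaries.

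\subsection{Notation}
Implied constants may depend on $\gamma$ and on fixed exponents. We write $A\lessapprox B$ if $A\lesssim_\epsilon N^\epsilon B$ for every $\epsilon>0$, and $A\approx B$ if also $B\lessapprox A$. Labels are integers, and $e(t)=e^{2\pi it}$. Shannon entropy and mutual information are denoted by $\HH$ and $\II$. After a translation we assume $\gamma(0)=0$.

\subsection{Previous Work}
The study of these operators goes back to Stein and Wainger \cite{SW}. Kim \cite{Kim} and Dendrinos--Hughes--Vitturi \cite{DHV} used Christ's refinements \cite{Ch} to reduce it to Diophantine counting. The results of \cite{HKLMY} and \cite{Gl} on the moment curve use Vinogradov's mean value theorem. Wooley \cite{W26} recently proved the sharp mean value estimate with the linear equation removed. Huang and Yu settled the one-dimensional curves $n^3$ \cite{HY1} and $n^k$, $k\ge4$ \cite{HY2}. The second paper uses an estimate of Davidson and Wooley \cite{DW}, which rests on a recently announced proof of the weak Bombieri--Lang conjecture. Nothing of that kind is used here.

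Several ideas are borrowed. The summations in Sections \ref{sec:op} and \ref{sec:cor} follow \cite{HY1,HY2}, and adjoining coordinates to a curve is taken from \cite{HKLMY}. Section \ref{sec:inc} combines the $p$-adic rescaling of Linnik's method and efficient congruencing \cite{W19} with the scale-by-scale arguments of \cite{Gu,HS}. Our averages over moduli are in the spirit of the larger sieve \cite{Ga}. The exponents in Theorem \ref{thm:inc} are those of one endpoint of Christ's continuous theorem \cite{Ch}.

\subsection{Applications}
For $Q\in\Z[X]$, let $A_N^Q$ be the average on $\Z$ along $Q$.

\begin{corollary}\label{cor:poly}
If $\deg Q=k\ge4$ and $0\le\frac2p-1\le\frac{2}{k^2+2k+7}$, then
$$\|A_N^Q\|_{\ell^p\to\ell^{p'}}\lesssim N^{-k(\frac2p-1)}.$$
\end{corollary}

For large $k$ this range is about twice the range $\frac2p-1\le\frac1{k^2+k-1}$ of \cite{Gl}.

\section{Proof of Theorem \ref{thm:main} from Theorem \ref{thm:count}}\label{sec:op}

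Put $s=D/(2D-1)$. We claim that, for some $c>0$,
\begin{equation}\label{eq:W}
\cI_N\lesssim N^{1-s}M^{2s}W_N(M),\qquad W_N(M)=w(M^2/N)+w(M/N^D),
\end{equation}
where $w(t)=\min(t,1/t)^c$. Let $R=\cI_N/(N^{1-s}M^{2s})$. The trivial bounds $\cI_N\le kM^2$ and $\rho\le N$ give $R\lesssim(M^2/N)^{1-s}$ and $R\le(N^D/M)^{2s-1}$. These prove \eqref{eq:W} when $M^2\le N$ or $M\ge N^D$. In between, either $\rho<\sqrt{2N}$, and $R\lesssim(N/M^2)^{s-1/2}$, or Theorem \ref{thm:count} applies, and
$$R\lesssim(M/N^D)^{\frac1{2D-1-\delta}-\frac1{2D-1}}.$$
This proves the claim.

Let $t=1-\lambda$ and $\kappa=\max(0,1-t/s)=\max(0,1+t/D-2t)$. If $t\le s$, take a geometric mean of \eqref{eq:W} and $\cI_N\le N\min(|E|,|F|)$, with weight $\vartheta=t/s$ on \eqref{eq:W}. If $t>s$, use $\cI_N\lesssim M^2$ instead, with $\vartheta=(1-t)/(1-s)$. In both cases
$$N^{t-1}\cI_N\lesssim M^{2t}\min(|E|,|F|)^\kappa\,W_N(M)^\vartheta.$$
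The sum of $W_N(M)^\vartheta$ over dyadic $N$ is bounded uniformly in $M$. Hence
\begin{equation}\label{eq:sets}
\langle I_\lambda1_E,1_F\rangle\lesssim(|E||F|)^t\min(|E|,|F|)^\kappa.
\end{equation}

Now let $p,q$ satisfy the three conditions, and put $x=1/p$, $y=1/q'$. Then $x,y>t$ and $x+y-2t\ge\kappa$. Take finitely supported $f,g\ge0$. Grouping their values by rank, we may write
\begin{equation}\label{eq:dec}
f\le\sum_{i\ge0}u_i2^{-ix}1_{E_i},\qquad g\le\sum_{j\ge0}v_j2^{-jy}1_{F_j},
\end{equation}
with $|E_i|=2^i$, $|F_j|=2^j$, $\|u\|_p\lesssim\|f\|_p$ and $\|v\|_{q'}\lesssim\|g\|_{q'}$. By \eqref{eq:sets} and $q'\le p'$,
$$\langle I_\lambda f,g\rangle\lesssim\sum_{i,j}u_iv_j2^{-(\min(x,y)-t)|i-j|}\lesssim\|u\|_p\|v\|_{p'}\lesssim\|f\|_p\|g\|_{q'}.$$
Duality and monotone convergence prove sufficiency.

Conversely, testing $I_\lambda$ and its adjoint on a point mass forces $n^{-\lambda}$ to lie in $\ell^q$ and $\ell^{p'}$. This gives the two strict inequalities. The indicator of a box with sides $CN^{k_i}$ gives $N^{t+D/q}\lesssim N^{D/p}$, which is the remaining condition. \qed

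\section{Proof of Theorem \ref{thm:inc}}\label{sec:inc}

In this section $p$ denotes a prime, logarithms and entropies are taken to base $N$, and $\Delta=\Delta_k$. Constants in $O(\cdot)$ depend only on $k$.

\subsection{Reductions}
Let $\Gamma(n)=(n,\dots,n^k)$. A finite nonempty $G\subset\Z^k\times\Z$ is a bipartite graph in which $(x,n)$ joins the left vertex $x$ to the right vertex $y=x+\Gamma(n)$. The reflection $(x,n)\mapsto(-y,n)$ exchanges the sides. Call $G$ an \emph{$(a,b)$-graph} if its labels lie in an interval of length $2N$, all left degrees are at least $N^a$, and all right degrees are at least $N^b$.

In Theorem \ref{thm:inc}, repeatedly delete left vertices of degree below $\alpha/4$ and right vertices of degree below $\beta/4$. At most half of the edges are lost. Since $\widetilde\gamma=\widetilde\gamma(0)+B\Gamma$ for an injective integer matrix $B$, each remaining component is isomorphic to a graph for $\Gamma$. It therefore suffices to prove, for small $\epsilon>0$ and $N$ large in terms of $k,\epsilon$, that every $(a,b)$-graph with $a,b\ge2\epsilon$ satisfies
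\begin{equation}\label{eq:goal}
\log|G|\ge\Psi(a,b)-O(\epsilon).
\end{equation}
Here
$$\Psi(a,b)=\frac{\Delta+1}2(a+b)-\frac{\Delta+1-2k}2\sqrt{(a-b)^2+\epsilon^2}$$
equals $k\max(a,b)+(\Delta+1-k)\min(a,b)+O(\epsilon)$. We may assume $|G|\le N^{\Delta+2}$.

\begin{lemma}[cf.\ \cite{ANSTV}]\label{lem:unif}
Given $J$ partitions of a finite nonempty set $G$, there is $G'\subset G$ with $|G'|\ge|G|/L$, where $L=2J(1+\log_2|G|)^J$, having two properties. Every part that meets $G'$ keeps at least $1/L$ of its elements. Any two parts of one partition that meet $G'$ have original sizes within a factor $2$.
\end{lemma}

\begin{proof}
By pigeonholing, at least $2J|G|/L$ elements share the dyadic sizes of their $J$ parts. From these, repeatedly delete what is left of a part whenever it is less than $1/L$ of that part. At most $J|G|/L$ elements are deleted.
\end{proof}

\subsection{Cells}
Let $A_\xi$ be the unipotent integer matrix with $\Gamma(\xi+n)=\Gamma(\xi)+A_\xi\Gamma(n)$. Its $l$th column is $\Gamma^{(l)}(\xi)/l!$. Fix $p>k$ and write $[\,\cdot\,]_m$ for reduction modulo $p^m$. The lattice
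$$\Lambda_m(\xi)=A_\xi\operatorname{diag}(p^m,p^{2m},\dots,p^{km})\Z^k$$
depends only on $[\xi]_m$. A \emph{cell of level $m$} consists of the edges with given $[n]_m$ and given $y\bmod\Lambda_m(n)$. The identity
\begin{equation}\label{eq:rescale}
\Gamma(\xi+p^mn)=\Gamma(\xi)+A_\xi\operatorname{diag}(p^m,\dots,p^{km})\Gamma(n)
\end{equation}
shows that using $x$ in place of $y$ gives the same cells. It also shows that each cell is isomorphic to a graph for $\Gamma$, with the diameter of its label set divided by $p^m$.

Let $(X,T)$ be a uniformly random edge, $Y=X+\Gamma(T)$, and let $C_m$ be its cell. Put
$$u(m)=\HH([T]_m\mid X),\qquad v(m)=\HH([T]_m\mid Y).$$
Resample $T$ conditionally on $X$, or on $Y$, and consider the probability that the new label is congruent to $T$ modulo $p$. Let $\pi$ be the larger of these two probabilities.

\begin{lemma}\label{lem:ent}
For $m\ge1$,
$$\HH(C_m)\ge v(m)+\sum_{i=1}^ku(im)-O\big((1+m\pi)\log p\big).$$
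The same holds with $u$ and $v$ exchanged.
\end{lemma}

\begin{proof}
By reflection it is enough to prove the first statement. Choose $T_1,\dots,T_k$ so that $T,T_1,\dots,T_k$ are conditionally independent and identically distributed given $Y$. Put $X_a=Y-\Gamma(T_a)$ and $\Theta=([T]_1,[T_1]_1,\dots,[T_k]_1)$. Each $(X_a,T_a)$ has the law of $(X,T)$, and $\HH(\Theta)=O(\log p)$.

Let $Z_s\in\F_p^k$ be the $s$th $p$-adic digit of $Y$. For $0\le i<k$ and $im\le s<(i+1)m$, let $V_s\subset\F_p^k$ be spanned by the first $i$ columns of $A_T$, and put $\bar Z_s=Z_s\bmod V_s$. If $h\in\Lambda_m(T)\cap p^s\Z^k$, then $p^{-s}h\bmod p$ lies in $V_s$. So $C_m$ and $[Y]_s$ determine $\bar Z_s$. By the chain rule, with sums over $0\le s<km$,
$$\HH(C_m\mid[T]_m)\ge\sum_s\II(C_m;Z_s\mid[Y]_s,[T]_m,\Theta)\ge\sum_s\HH(\bar Z_s\mid[Y]_s,[T]_m,\Theta).$$
As $\bar Z_s$ is a function of $Z_s$ and $\Theta$, dropping $[T]_m$ from the conditioning increases the last sum by at most
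$$\sum_s\II(Z_s;[T]_m\mid[Y]_s,\Theta)\le\II(Y;[T]_m)+\HH(\Theta).$$
Since $\HH([T]_m)-\II(Y;[T]_m)=v(m)$, we obtain
\begin{equation}\label{eq:layers}
\HH(C_m)\ge v(m)+\sum_s\HH(\bar Z_s\mid[Y]_s,\Theta)-O(\log p).
\end{equation}

With probability $1-O(\pi)$, the entries of $\Theta$ are distinct. In that case $\Gamma'(T_1),\dots,\Gamma'(T_{k-i})$ form a basis of $\F_p^k/V_s$, because a nonzero polynomial of degree less than $k$ cannot vanish at $T_1,\dots,T_{k-i}$ and to order $i$ at $T$. The vector $Z_s\bmod\Gamma'(T_a)$ determines every coordinate of $\bar Z_s$ in this basis except the $a$th, and together with the $a$th it determines $Z_s$. The chain rule over the coordinates gives
$$\HH(\bar Z_s\mid[Y]_s,\Theta)\ge\sum_{a\le k-i}\HH\big(Z_s\mid Z_s\bmod\Gamma'(T_a),[Y]_s,\Theta\big)-O(\pi\log p).$$

For $s\ge1$ we have $\Gamma(n+p^sh)\equiv\Gamma(n)+p^sh\Gamma'(n)\pmod{p^{s+1}}$. Thus $X_a$ and $[T_a]_s$ determine both $[Y]_s$ and $Z_s\bmod\Gamma'(T_a)$. Together with $Z_s$, they determine $[T_a]_{s+1}$ through the first coordinate. So the $a$th term above is at least $\HH([T_a]_{s+1}\mid X_a,[T_a]_s,\Theta)$. The index $a$ occurs for $s<(k-a+1)m$, and its terms with $s\ge1$ telescope to
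$$\HH([T_a]_{(k-a+1)m}\mid X_a,\Theta)\ge u((k-a+1)m)-\HH(\Theta).$$
Inserting this in \eqref{eq:layers} proves the lemma.
\end{proof}

\subsection{The iteration}
Set $m_0=\lceil1/\epsilon\rceil$, $m_1=m_0k^{m_0}$ and $\eta=\epsilon^2/(2m_1)$. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in the graph.

Every $(a,b)$-graph with $a,b\ge\epsilon$ admits a prime $p\in[N^\eta,2N^\eta]$ for which $\pi\le N^{-\eta/2}$. Indeed, the two labels defining $\pi$ coincide with probability at most $N^{-\epsilon}$. Otherwise their difference has at most $2/\eta$ prime factors in this interval, and we average over its primes.

Suppose $a,b\ge2\epsilon$, and choose such a $p$. Apply Lemma \ref{lem:unif} to the partitions of $G$ by $(x,[n]_s)$ and by $(y,[n]_s)$, for $0\le s\le m_1$. From now on $u,v,\pi$ refer to the resulting graph $G'$. Its value of $\pi$ is larger by a factor of at most $L^2$, so $\pi=o(1)$. For $m\le m_1$, the proportion of the edges at a left vertex that lie in a given occupied class modulo $p^m$ is constant up to a factor $N^{o(1)}$. It is therefore $N^{-u(m)+o(1)}$, and similarly on the right. By \eqref{eq:rescale}, each cell of level $m$ is an $(a',b')$-graph with
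$$a'=a-u(m)-o(1),\qquad b'=b-v(m)-o(1).$$

Let $(c_1,c_2)=\nabla\Psi(a,b)$. Then $c_1+c_2=\Delta+1$ and $1\le c_1,c_2\le\Delta$, so for some $\omega\in[0,1]$,
$$c_1=\omega\Delta+1-\omega,\qquad c_2=(1-\omega)\Delta+\omega.$$
Define
$$\phi(m)=\frac{\omega u(m)+(1-\omega)v(m)}{m\log p}\in[0,1].$$
Start from $m=m_0$, and replace $m$ by $im$ whenever $i\le k$ and $\phi(im)<\phi(m)-\epsilon$. This can happen at most $m_0$ times. We end with $m_0\le m\le m_1$ such that $\phi(im)\ge\phi(m)-\epsilon$ for all $i\le k$.

Put $z=m\log p$. Then $\eta\le z\le\epsilon^2$ and $\log p\le\epsilon z$. Combining the two forms of Lemma \ref{lem:ent} with weights $\omega$ and $1-\omega$ gives
$$\HH(C_m)\ge c_1u(m)+c_2v(m)-O(\epsilon z)-o(1).$$
The second derivatives of $\Psi$ are $O(1/\epsilon)$, and $u(m),v(m)\le z$. So by Taylor's theorem,
$$\Psi(a,b)-\Psi(a',b')\le c_1u(m)+c_2v(m)+O(\epsilon z)+o(1).$$
Let $G^*$ be the smallest nonempty cell of $G'$, rescaled. Then $\log|G|\ge\HH(C_m)+\log|G^*|$, whence
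\begin{equation}\label{eq:step}
\log|G|-\Psi(a,b)\ge\log|G^*|-\Psi(a',b')-O(\epsilon z)-o(1).
\end{equation}
Moreover $a',b'\ge\epsilon$, and the diameter of the label set has shrunk by a factor of at least $N^z$.

Repeat this step, with a new prime each time, as long as both parameters are at least $2\epsilon$. The values of $z$ add up to at most $2$. So there are at most $2/\eta$ steps, and the total error in \eqref{eq:step} is $O(\epsilon)$.

We finish with an $(a,b)$-graph $G^\dagger$ for which $\epsilon\le\min(a,b)<2\epsilon$. Choose one more prime, and apply Lemma \ref{lem:ent} to $G^\dagger$ with the least $m$ such that $p^m>2N$. Now $u(im)\ge a$ and $v(im)\ge b$, so
$$\log|G^\dagger|\ge k\max(a,b)-O(\epsilon)\ge\Psi(a,b)-O(\epsilon).$$
This proves \eqref{eq:goal}. \qed

\section{Proof of Theorem \ref{thm:count}}\label{sec:count}

We may assume that $N$ is large. We first prove a version with a loss.

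\begin{proposition}\label{prop:loss}
Let $\gamma$ be admissible and fix $\epsilon_0>0$. If $\rho\ge N^{1/2+\epsilon_0}$, then
$$M\gtrapprox N^D(\rho/N)^{2D-9/8}.$$
\end{proposition}

Tile $\Z^d$ by boxes with sides $N^{k_i}$. Each box is joined to $O(1)$ others, so by Cauchy--Schwarz the parts of $E$ and $F$ in some pair of boxes have ratio $\gtrsim\rho$. Passing to subsets can only decrease $M$. We may therefore assume in Proposition \ref{prop:loss} that $E$ and $F$ each lie in one box. Note also that both average degrees are at most $N$, and hence at least $\rho^2/N$.

\subsection{Type (i)}
Adjoin the components $n^l$ for all missing degrees $l$. Replace $E$ and $F$ by their products with $\prod_l[1,(2N)^l]$ and $\prod_l[1,2(2N)^l]$. The new curve is complete, there are $\sim N^{\Delta_k-D}\cI_N$ edges, and the average degrees change by bounded factors. Since $k\le\Delta_k+1-k$, Theorem \ref{thm:inc} gives
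$$N^{\Delta_k-D}\cI_N\gtrapprox N^{\Delta_k+1}(\rho/N)^{2(\Delta_k+1-k)}.$$
Dividing by $\rho$, we find for every curve with $k\ge2$ that
\begin{equation}\label{eq:lift}
M\gtrapprox N^D(\rho/N)^{2(\Delta_k-k)+1}.
\end{equation}
For type (i) the exponent is at most $2D-3$, which proves the proposition.

\subsection{The product graph}
Suppose the degrees of $\gamma$ are $1,\dots,j,j+2,\dots,k$, where $0\le j<d$. This covers types (ii) and (iii). Put $\theta=1/\Delta_k$. For $2N\le\xi<4N$, let
$$\gamma_\xi(n)=(\gamma(n),-\gamma(\xi-n))\in\Z^{2d}.$$
If $P_i=a_iX^{k_i}+a_i'X^{k_i-1}+\cdots$ with $i>j$, then
\begin{equation}\label{eq:R}
P_i(n)-(-1)^{k_i}P_i(\xi-n)=R_i(\xi)n^{k_i-1}+\text{lower terms},
\end{equation}
where $R_i(\xi)=k_ia_i\xi+2a_i'\ne0$. Hence $\gamma_\xi$ is complete of degree $k$.

Let $\mathcal L_\xi\subset\Z^{2d}$ be the group generated by the differences $\gamma_\xi(n)-\gamma_\xi(n')$. The substitution $n\mapsto\xi-n$ shows that it is invariant under exchanging the two factors $\Z^d$. Define
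$$L_\xi=\{h\in\Z^d:(h,0)\in\mathcal L_\xi\},\qquad\mathcal Q(E)=\frac1{N|E|}\sum_\xi\ \sum_{C\in\Z^d/L_\xi}|E\cap C|^{1+\theta}.$$

\begin{lemma}\label{lem:prod}
We have $\rho^2/N\lessapprox|F|^\theta\mathcal Q(E)$, and likewise with $E$ and $F$ exchanged.
\end{lemma}

\begin{proof}
Theorem \ref{thm:inc} implies that, for a complete curve of degree $k$, any finite sets $E',F'$ are joined by $\lessapprox(|E'|+|F'|)^{1+\theta}$ edges, uniformly in the curve. Indeed, put $\sigma=|G|/(|E'|+|F'|)$. Either $\sigma\le N^\epsilon$, or $|G|\gtrsim N^{-\epsilon}\sigma^{\Delta_k+1}$.

Take two edges $y_1=x_1+\gamma(n_1)$ and $y_2=x_2+\gamma(n_2)$, and put $\xi=n_1+n_2$. Then
$$(y_1,x_2)=(x_1,y_2)+\gamma_\xi(n_1),$$
which is an edge for $\gamma_\xi$ from $E\times F$ to $F\times E$. Such edges send each coset of $\mathcal L_\xi$ into a single coset. Apply the bound above coset by coset, and use the symmetry of $\mathcal L_\xi$. This gives
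$$\cI_N^2\lessapprox\sum_\xi\ \sum_{\mathcal C\in\Z^{2d}/\mathcal L_\xi}|(E\times F)\cap\mathcal C|^{1+\theta}.$$
Write $E\times F$ as the union of the sets $E\times\{y\}$. By Minkowski's inequality, the right side is at most $|F|^{1+\theta}N|E|\mathcal Q(E)$. Divide by $N|E||F|$. Splitting in the other factor gives the second statement.
\end{proof}

By definition, each $h\in L_\xi$ comes from a finitely supported integer measure $\mu$ on $\Z$ of total mass zero, with
\begin{equation}\label{eq:mu}
h_i=\int P_i(n)\,d\mu(n),\qquad\int P_i(\xi-n)\,d\mu(n)=0\qquad(1\le i\le d).
\end{equation}

\subsection{Type (ii)}
View $E$ as a tree whose nodes at depth $i$ are the initial segments $(x_1,\dots,x_i)$ of its points.

\begin{lemma}\label{lem:hash}
Suppose $E$ lies in a box with sides $N^{k_i}$, and each node at depth $i-1$ has at most $2b_i$ children, where $1\le b_i\le N^{k_i}$. Then
$$\mathcal Q(E)\lessapprox\prod_{i>j}b_i^{(1-1/k_i)\theta}.$$
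\end{lemma}

\begin{proof}
Let $h\in L_\xi$. By \eqref{eq:mu}, $\mu$ annihilates all polynomials of degree at most $j$, so $h_1=\dots=h_j=0$. Suppose that $i>j$ and $h_1=\dots=h_{i-1}=0$. Then \eqref{eq:R} and \eqref{eq:mu} show that $\mu$ annihilates all polynomials of degree at most $k_i-2$. Consequently $h_i=R_i(\xi)\int n^{k_i-1}d\mu$ is divisible by $R_i(\xi)$.

For $x\in E$ and $i>j$, let $c_i(x,\xi)$ count the children of $(x_1,\dots,x_{i-1})$ whose last entry is congruent to $x_i$ modulo $R_i(\xi)$. Put $c(x,\xi)=\prod_{i>j}c_i(x,\xi)$. Let $S=E\cap C$ be nonempty, with $C$ a coset of $L_\xi$. In the tree of $S$, the node $(x_1,\dots,x_{i-1})$ has one child if $i\le j$, and at most $c_i(x,\xi)$ children if $i>j$. A uniform random descent of that tree thus reaches $x$ with probability at least $1/c(x,\xi)$. So $\sum_{x\in S}1/c(x,\xi)\le1$, and Jensen's inequality gives
$$|S|^{1+\theta}\le\sum_{x\in S}c(x,\xi)^\theta.$$

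The map $\xi\mapsto R_i(\xi)$ is injective. By the divisor bound, a nonzero integer of size at most $N^{k_i}$ is divisible by $R_i(\xi)$ for $\lessapprox1$ values of $\xi$. Therefore
$$\frac1N\sum_\xi c_i(x,\xi)\lessapprox1+\frac{b_i}N\lesssim b_i^{1-1/k_i}.$$
Since $(d-j)\theta\le1$, H\"older's inequality in $\xi$ completes the proof.
\end{proof}

Sort the nodes by the dyadic number of their children, working from the leaves to the root. This partitions each of $E,F$ into $O((\log N)^d)$ uniform trees. Some pair of them has ratio $\gtrapprox\rho$. So assume that every node of $E$ at depth $i-1$ has between $b_i$ and $2b_i$ children, and similarly for $F$ with $b_i'$.

Project $E$, $F$ and $\gamma$ to the first $l$ coordinates. A projected edge has $\lesssim\min(\prod_{i>l}b_i,\prod_{i>l}b_i')$ preimages, so the projected sets still have ratio $\gtrapprox\rho$. Define
$$\rho^2=N^{2-\nu},\qquad b_ib_i'=N^{2e_i},\qquad\sigma_l=\sum_{i\le l}\big(e_i-k_i(1-\nu)\big).$$
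The following inequalities hold up to $o(1)$. Applying \eqref{eq:lift} to the first $j$ coordinates gives
$$\sigma_j\ge(j-\tfrac12)\nu\ge\tfrac32\nu.$$
For $l>j$, apply Lemmas \ref{lem:prod} and \ref{lem:hash} to the first $l$ coordinates and average the two resulting bounds:
$$\Delta_{k_l}(1-\nu)\le\sum_{i\le l}e_i+\sum_{j<i\le l}\Big(1-\frac1{k_i}\Big)e_i.$$
Since $\Delta_{k_l}=\sum_{i\le l}k_i+\sum_{j<i\le l}(k_i-1)$, this says
$$\sigma_l+\sum_{j<i\le l}\Big(1-\frac1{k_i}\Big)(\sigma_i-\sigma_{i-1})\ge0.$$
Summation by parts turns it into
$$\Big(2-\frac1{k_l}\Big)\sigma_l\ge\Big(1-\frac1{j+2}\Big)\sigma_j+\sum_{j<i<l}\Big(\frac1{k_i}-\frac1{k_{i+1}}\Big)\sigma_i.$$
By induction every $\sigma_l$ with $l\ge j$ is nonnegative, and hence $\sigma_d\ge\frac12\cdot\frac34\cdot\frac32\nu=\frac9{16}\nu$. Thus
$$M\gtrapprox N^{D(1-\nu)+9\nu/16}=N^D(\rho/N)^{2D-9/8}.$$

\subsection{Type (iii)}
Here $P_i(n)\equiv(-1)^{k_i}P_i(\xi-n)\pmod\xi$, so \eqref{eq:mu} gives $L_\xi\subset\xi\Z^d$. Apply Lemma \ref{lem:unif} to the two partitions of the edges by endpoint, and discard isolated vertices. We obtain a subgraph with all degrees $\approx\alpha$ on $E$ and $\approx\beta$ on $F$, where $\alpha\beta\gtrapprox\rho^2$. Put
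$$\Pi=\alpha^{\lceil d/2\rceil}\beta^{\lfloor d/2\rfloor},\qquad\Pi'=\alpha^{\lfloor d/2\rfloor}\beta^{\lceil d/2\rceil}.$$
We claim that
\begin{equation}\label{eq:Q}
\mathcal Q(E)\lessapprox(|E|/\Pi')^\theta.
\end{equation}

Consider walks of length $d$ in this subgraph that start in $E$ and have distinct labels $\mathbf n=(n_1,\dots,n_d)$. Each point of $E$ starts $\gtrapprox\Pi$ of them. There are $\lessapprox|E|\Pi/\Pi'$ possible endpoints $z$. For each $z$, the set $\Omega_z$ of label sequences has size $\lessapprox\Pi'$, and the starting point is $z-\Phi(\mathbf n)$, where
$$\Phi(\mathbf n)=\sum_{a=1}^d(-1)^{a-1}\gamma(n_a).$$
For a class $C$ modulo $\xi\Z^d$, let $r_z(\xi,C)$ count the $\mathbf n\in\Omega_z$ with $z-\Phi(\mathbf n)\in C$. Then
\begin{equation}\label{eq:walks}
\Pi\,|E\cap C|\lessapprox\sum_zr_z(\xi,C).
\end{equation}

The Jacobian $J(\mathbf n)$ of $\Phi$ is a nonzero constant times $\prod_{a<b}(n_a^2-n_b^2)$, with an extra factor $\prod_an_a$ in the even case. So $J(\mathbf n)$ is a nonzero integer of size $N^{O(1)}$. Let $g(\mathbf n,\xi)$ be the largest divisor of $\xi$ composed of primes dividing $J(\mathbf n)$.

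Fix $\xi$, $C$ and one of the $\lessapprox1$ possible values $g$. By B\'ezout's theorem and Hensel's lemma, the congruence $z-\Phi(\mathbf n)\in C$ has at most $k^d$ nonsingular solutions modulo each prime power exactly dividing $\xi/g$. Hence it has $\lessapprox1$ such solutions modulo $\xi/g$, and each lifts to at most $g^d$ points of $[N,2N)^d$. As $d\theta\le1$, it follows that
$$\sum_Cr_z(\xi,C)^{1+\theta}\lessapprox\sum_{\mathbf n\in\Omega_z}g(\mathbf n,\xi).$$
For fixed $\mathbf n$, the number of $g\le4N$ composed of primes dividing $J(\mathbf n)$ is at most $(4N)^\epsilon\prod_{p\mid J(\mathbf n)}(1-p^{-\epsilon})^{-1}$ for every $\epsilon>0$, which is $\lessapprox1$. Each such $g$ divides at most $4N/g$ values of $\xi$. Therefore
$$\frac1N\sum_\xi\sum_Cr_z(\xi,C)^{1+\theta}\lessapprox\Pi'.$$
Apply Minkowski's inequality to \eqref{eq:walks}. Since the cosets of $L_\xi$ refine those of $\xi\Z^d$, we get
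$$(|E|\mathcal Q(E))^{\frac1{1+\theta}}\lessapprox\frac{|E|}{\Pi'}\,(\Pi')^{\frac1{1+\theta}},$$
which is \eqref{eq:Q}.

Symmetrically, $\mathcal Q(F)\lessapprox(|F|/\Pi)^\theta$. Multiplying the two bounds of Lemma \ref{lem:prod} gives $M^2\gtrapprox\rho^d(\rho^2/N)^{\Delta_k}$. For both parities $\Delta_k+d=2D$, so
$$M\gtrapprox N^D(\rho/N)^{2D-d/2}.$$
As $d\ge3$, this completes the proof of Proposition \ref{prop:loss}. \qed

\subsection{Removing the loss}
For very large $\rho$ we use the circle method. Let $S(\zeta)=\sum_{N\le n<2N}e(\zeta\cdot\gamma(n))$ for $\zeta\in\mathbb T^d$.

\begin{lemma}\label{lem:major}
There are $\delta_1>0$ and $1<r<2D-1$ such that
$$\int_{|S|\ge N^{1-\delta_1}/2}|S|^r\lesssim N^{r-D}.$$
\end{lemma}

\begin{proof}
Suppose $|S(\zeta)|\ge N^{1-\delta_1}/2$. Weyl's inequality \cite[Proposition 4.3]{GT} gives a positive integer $q\lesssim N^{C\delta_1}$ such that, for each $l\ge1$, $q$ times the coefficient of $n^l$ in $\zeta\cdot\gamma(n)$ is within $O(N^{C\delta_1-l})$ of an integer. The coefficients of the $n^{k_i}$ depend triangularly on $\zeta$. So for small $\delta_1$, after changing $q$,
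$$\zeta=a/q+\varphi,\qquad q\le N^{1/10},\qquad(a_1,\dots,a_d,q)=1,\qquad|\varphi_i|\le N^{1/10-k_i}.$$
Splitting into classes modulo $q$ gives $S(\zeta)=\mathcal G(a/q)V(\varphi)+O(N^{1/5})$, where
$$\mathcal G(a/q)=\frac1q\sum_{n=1}^qe(a\cdot\gamma(n)/q),\qquad V(\varphi)=\int_N^{2N}e(\varphi\cdot\gamma(t))\,dt.$$
Thus $|S|\lesssim|\mathcal GV|$ on the set of integration.

The rescaled curves $(N^{-k_i}P_i(Nt))_i$ converge smoothly on $[1,2]$ to a curve whose first $d$ derivatives are independent. Van der Corput's lemma \cite[Chapter VIII]{St} gives $|V(\varphi)|\lesssim N(1+\sum_iN^{k_i}|\varphi_i|)^{-1/d}$. Hence $\int|V|^r\lesssim N^{r-D}$ for $r>d^2$, and $d^2<2D-1$. It remains to find $r<2D-1$ for which $\sum_{a/q}|\mathcal G(a/q)|^r$ converges.

For the moment curve of degree $k\ge3$, this series converges when $r>\Delta_k+2$, by a theorem of Hua \cite[Theorem 2.4]{ACK}. The map from $a/q$ to the coefficients of $a\cdot\gamma/q$ modulo $1$ has finite kernel, so the same holds for $\gamma$. This suffices when $2D-\Delta_k\ge4$. For type (i) we have $2D-\Delta_k\ge\Delta_k-2k+4\ge4$, and for type (ii) we have $2D-\Delta_k=\Delta_j+d-j\ge4$.

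For type (iii) we use the Euler product. The bounds of Weil and Hua \cite[Chapter 2]{ACK} give $|\mathcal G(a/p)|\lesssim p^{-1/2}$ and $|\mathcal G(a/p^l)|\lesssim p^{-l/k}$ for primes $p$. For $l\ge2$ also $|\mathcal G(a/p^l)|\lesssim p^{-1}$, since for large $p$ only the $O(1)$ critical residues contribute. There are at most $p^{ld}$ numerators, so for $r>kd$ the Euler factor is $1+O(p^{d-r/2}+p^{kd-r})$. The series thus converges for $r>kd+1$. Finally, $kd+1<2D-1$ because $2D\ge kd+d$ and $d\ge3$.
\end{proof}

We now prove Theorem \ref{thm:count}, with $\delta=\min(\frac1{16},2D-1-r)$ and $\epsilon_0=1/(10D)$. There are three ranges.

First let $\rho\ge N^{1-\delta_1}$. Write $\cI_N$ as a Fourier integral and split it at $|S|=\rho/2$. By Plancherel's theorem and Lemma \ref{lem:major},
$$\rho M\le\frac{\rho M}2+M^2\int_{|S|>\rho/2}|S|\le\frac{\rho M}2+O(M^2\rho^{1-r}N^{r-D}).$$
Hence $M\gtrsim N^D(\rho/N)^r$, as required.

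Next let $N^{1/2+\epsilon_0}\le\rho<N^{1-\delta_1}$. Proposition \ref{prop:loss} applies, and the spare factor $(N/\rho)^{1/16}\ge N^{\delta_1/16}$ absorbs its loss.

Finally let $\sqrt{2N}\le\rho<N^{1/2+\epsilon_0}$. By the divisor bound, an equation $P_d(n)-P_d(n')=h$ has $\lessapprox1$ solutions with distinct $n,n'\in[N,2N)$. Counting pairs of edges with a common endpoint in $F$, Cauchy--Schwarz gives
$$\cI_N^2\le|F|\big(N|E|+O_\epsilon(N^\epsilon|E|^2)\big).$$
Since $\rho^2\ge2N$, this forces $|E|\gtrapprox N$, and symmetrically $|F|\gtrapprox N$. In this range the lower bound to be proved is at most $N^{3/4}$, so we are done. \qed

\section{Proof of Corollaries \ref{cor:avg} and \ref{cor:poly}}\label{sec:cor}

Let $T_Nf(x)=\sum_{N\le n<2N}f(x-\gamma(n))$, and take $1/p=1/q'=s$ in \eqref{eq:dec}. By \eqref{eq:W},
$$\langle T_Nf,g\rangle\lesssim N^{1-s}\sum_{h\ge0}W_N(2^{h/2})\sum_{i+j=h}u_iv_j\lesssim N^{1-s}\|u\|_2\|v\|_2.$$
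As $1/s<2$, the last expression is $\lesssim N^{1-s}\|f\|_{1/s}\|g\|_{1/s}$. Summing over dyadic scales shows that $A_N$ has norm $\lesssim N^{-s}$ at the point $(1/p,1/q')=(s,s)$. At $(1,0)$, $(0,1)$ and $(1,1)$ its norm is at most $1$, $1$ and $k/N$. Riesz--Thorin interpolation on the three triangles with vertex $(s,s)$ gives the upper bound in Corollary \ref{cor:avg}. The three lower bounds come from the indicators of a box with sides $CN^{k_i}$, of $-\gamma([1,N])$, and of a point.

For Corollary \ref{cor:poly}, choose $j\in\{2,3\}$ with $j\equiv k\pmod2$. Let $\gamma$ be the curve of type (ii) whose last component is $Q$ and whose other components are monomials. Then
$$2D-1=\Delta_k+\Delta_j+\frac{k-j}2-1\le\frac{k^2+2k+7}2.$$
So for the stated $p$, Corollary \ref{cor:avg} gives $\|A_N\|_{\ell^p\to\ell^{p'}}\lesssim N^{-D(2/p-1)}$. Apply this to $1_B\otimes f$, where $B=\prod_{i<d}[-N^{k_i},N^{k_i}]$. We obtain
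$$N^{(D-k)/p'}\|A_N^Qf\|_{p'}\lesssim N^{-D(2/p-1)}N^{(D-k)/p}\|f\|_p,$$
which is the desired estimate. \qed

\end{document}
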